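\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newcommand{\TCL}{\mathrm{TCL}}
\newcommand{\DTCL}{\mathrm{DTCL}}
\newcommand{\STCL}{\mathrm{STCL}}
\newcommand{\PDL}{\mathrm{PDL}}
\newcommand{\CPDL}{\mathrm{CPDL}}
\newcommand{\TC}{\mathit{TC}}
\newcommand{\DTC}{\mathit{DTC}}
\newcommand{\STC}{\mathit{STC}}
\newcommand{\ST}{\mathsf{ST}}
\newcommand{\lp}{\mathsf{loop}}
\newcommand{\tp}{\mathrm{tp}}
\newcommand{\Conn}{\mathrm{Conn}}
\newcommand{\Cond}{\mathsf{Cond}}
\newcommand{\Even}{\mathsf{Even}}
\newcommand{\vin}{\mathsf{in}}
\newcommand{\vout}{\mathsf{out}}
\newcommand{\seek}{\mathsf{seek}}
\newcommand{\climb}{\mathsf{climb}}
\newcommand{\first}{\mathsf{first}}
\newcommand{\nxt}{\mathsf{next}}
\newcommand{\done}{\mathsf{done}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\zero}{\mathbf{0}}

\theoremstyle{plain}
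\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Nondeterminism, Loops, and\\ Transitive Closure Logic on Trees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We separate Transitive Closure Logic ($\TCL$) from its deterministic fragment and from its modal fragment over finite ordered binary trees.
We exhibit a formula of Propositional Dynamic Logic ($\PDL$) with converse that cannot be expressed by any nesting of deterministic, or even symmetric, transitive closures.
Consequently tree-walking automata with nested pebbles cannot be determinised, however many pebbles are added.
On the other hand, we exhibit a parameter-free $\TCL$ sentence that cannot be expressed in $\PDL$ with converse.
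Consequently Regular XPath is strictly weaker than its extension by loops.
Both questions go back to 2006.
\end{abstract}

\section{Introduction}
\label{sec:intro}

\emph{Transitive Closure Logic} ($\TCL$) enriches first-order logic with reachability along definable binary relations.
It is a classical subject of descriptive complexity \cite{Imm87}, and it has lately acquired a cyclic proof theory \cite{CR20,DG22}.
In particular, Das and Girlando \cite{DG22} gave a hypersequent calculus that is cut-free complete for the standard translation of Propositional Dynamic Logic ($\PDL$).
Their calculus succeeds because it can postpone choosing the next point of a path.

This draws attention to two fragments of $\TCL$: the \emph{modal} fragment, to which their completeness theorem applies, and the \emph{deterministic} fragment $\DTCL$, in which the next point of a path never has to be chosen.
In this work we ask whether anything lies beyond them.
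Over arbitrary graphs both fragments are proper, the former by bisimulation invariance and the latter by \cite{GM95}.
Over finite words neither is, since all three logics define the regular languages.
The difficult case is that of \emph{finite ordered trees}.
There $\DTCL$ can define a linear order, and bisimulation invariance is no restriction at all.

This case has a long history.
Engelfriet and Hoogeboom \cite{EH07} showed that $\DTCL$ corresponds to deterministic tree-walking automata with nested pebbles, and positive $\TCL$ to nondeterministic ones.
Boja\'nczyk and Colcombet \cite{BC06} proved that automata without pebbles cannot be determinised.
Boja\'nczyk, Samuelides, Schwentick and Segoufin \cite{BSSS06} then found, for each $n$, a tree-walking language that no deterministic automaton with $n$ pebbles recognises.
Their language depends on $n$, so it remained possible that $\DTCL=\TCL$.
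On the modal side, $\PDL$ with converse ($\CPDL$) is known on trees as \emph{Regular XPath}.
Ten Cate \cite{tC06} showed that its extension by loops captures parameter-free $\TCL$.
Ten Cate and Segoufin \cite{tCS10} showed that its extension by relativisation to subtrees captures all of $\TCL$, and that $\TCL$ is weaker than monadic second-order logic.
It remained possible that these extensions add nothing, i.e.\ that $\CPDL=\TCL$.
To our knowledge both equalities have been open since.

We refute both.
Our first main result (Thm.~\ref{thm:stc}) is that a fixed $\CPDL$ formula is not expressible in $\DTCL$, nor even with \emph{symmetric} transitive closure.
The proof shows, by linear algebra, that undirected reachability cannot perceive the branching order of three leaves.
Our second main result (Thm.~\ref{thm:cpdl}) is that a fixed parameter-free $\TCL$ sentence is not expressible in $\CPDL$.
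The proof restricts a family of trees repeatedly, until no subformula of a given $\CPDL$ formula can tell its members apart.
In particular, even on finite trees, reasoning in $\TCL$ cannot be reduced to reasoning in either fragment by passing to an equivalent formula.

Both separating properties are derived from a single program, which we introduce in Sec.~\ref{sec:networks}.
There we also compare our methods with earlier ones.
Secs.~\ref{sec:stc} and~\ref{sec:cpdl} contain the two proofs and can be read independently.

\section{Preliminaries}
\label{sec:prelim}

A \emph{tree} is a finite tree, labelled by letters of a finite alphabet, in which every node has either no children or a left and a right child.
We regard it as a structure with equality, a predicate for each letter, and child relations $l$ and $r$.
A \emph{hole} is an unlabelled leaf.
If $C$ has one hole then $C[t]$ is the result of filling it with $t$.

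\subsection{Three closure operators}

\begin{definition}[Closure logics]
Let $A(x,y)$ be a formula, possibly with further free variables, called \emph{parameters}.
\begin{itemize}
\item $\TC(\lambda x,y.A)(u,v)$ says that there is a directed path from $u$ to $v$ whose steps satisfy $A$.
\item $\STC(\lambda x,y.A)(u,v)$ says the same for $A(x,y)\vee A(y,x)$.
\item $\DTC(\lambda x,y.A)(u,v)$ says the same for $A_d(x,y):=A(x,y)\wedge\forall z(A(x,z)\to z=y)$.
\end{itemize}
Paths may have length $0$; given equality, this convention does not affect expressivity.
The logics $\TCL$, $\STCL$ and $\DTCL$ extend first-order logic by the respective operator, with arbitrary nesting and negation.
\end{definition}

As in \cite{DG22}, closures are taken over elements rather than tuples.
For tuples, comparing $\DTC$ and $\TC$ on ordered trees amounts to comparing $\mathsf L$ and $\mathsf{NL}$ \cite{Imm87}.

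\begin{remark}[Deterministic closure is symmetric]
\label{rem:dtc}
It is well known that $\DTCL\subseteq\STCL$ in expressive power.
Indeed, in the graph defined by $A_d(x,y)\wedge x\neq v$, every vertex has at most one successor and $v$ has none.
So the undirected component of $v$ consists of exactly the vertices that reach $v$.
\end{remark}

\subsection{PDL with converse and loops}

Formulas and programs of $\CPDL$ over trees are generated as follows, where $p$ ranges over letters:
\[
\begin{array}{rcl}
A,B &::=& p \mid \neg A \mid A\wedge B \mid \langle\alpha\rangle A\\
\alpha,\beta &::=& l \mid r \mid l^- \mid r^- \mid A? \mid \alpha;\beta \mid \alpha\cup\beta \mid \alpha^*
\end{array}
\]
The semantics is the usual relational one, with $l^-$ and $r^-$ the converses of $l$ and $r$.
A tree satisfies a formula if its root does.
By Kleene's theorem, programs are interchangeable with finite automata whose transitions are labelled by the four moves and by tests.

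The logic $\CPDL+\lp$ also has formulas $\lp(\alpha)$, true at a node that is related to itself by $\alpha$.
The standard translation $\ST$ into $\TCL$, cf.~\cite{DG22}, extends to this logic by exchanging arguments for converses and setting $\ST(\lp(\alpha))(x):=\ST(\alpha)(x,x)$.
It produces parameter-free formulas.

\section{Interlude: trees that describe networks}
\label{sec:networks}

\subsection{Networks and gadgets}

We fix a number $W$ of \emph{tracks}, large enough for Dfns.~\ref{def:triple} and~\ref{def:hub} below.

\begin{definition}[Networks]
A \emph{letter} is a set of directed edges on $\{\text{here},\text{left},\text{right}\}\times\{1,\dots,W\}$.
The \emph{network} of a tree has vertices $(x,i)$, for $x$ a node and $i\leq W$.
The letter at $x$ contributes its edges, read as edges between vertices at $x$ and at its children; edges mentioning missing children are ignored.
We write $\vin(x):=(x,1)$ and $\vout(x):=(x,2)$.
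A tree \emph{conducts} if its network has a path from $\vin$ to $\vout$ of the root.
\end{definition}

An automaton that stores a track in its state can follow an edge of the network by at most two moves and one test of a letter.
So there is a program $\alpha_0$ relating $x$ to $y$ just if $\vin(x)$ reaches $\vout(y)$.
Our separating properties are the following.
\begin{itemize}
\item $\Cond$: the tree conducts. This is the $\CPDL$ formula $\langle\alpha_0\rangle\neg\langle l^-\cup r^-\rangle\top$.
\item $\Even$: the number of nodes satisfying $\lp(\alpha_0)$ is even. This is expressible in $\CPDL+\lp$, by a depth-first traversal that tests each node once and stores a parity.
\end{itemize}

\begin{definition}[Gadgets]
A \emph{gadget} is a tree with holes whose letters mention a hole $x$ only in edges into $\vin(x)$ and edges out of $\vout(x)$.
An \emph{assignment} gives each hole a value in $\{0,1\}$.
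Add an edge $\vin(x)\to\vout(x)$ for each hole $x$ of value $1$.
The \emph{value} of the gadget is $1$ if it then conducts, and $0$ otherwise.
\end{definition}

A path can enter the tree filling a hole $x$ only at $\vin(x)$, and leave it only at $\vout(x)$.
Hence a filled gadget conducts just if it has value $1$ under the assignment recording which fillers conduct.
Likewise, $\lp(\alpha_0)$ holds at $x$ just if its filler conducts.
The \emph{constants} are the leaf with no edges and the leaf with the single edge $\vin\to\vout$.

We shall describe gadgets using nodes with up to $19$ children.
Each such node stands for a fixed binary tree, along which each of its edges is subdivided using a track of its own.
Tracks $1$ and $2$ are used only at the root and the holes of a gadget.
The number of tracks needed is independent of the parameters $H$ and $N$ below.

\subsection{Two gadgets}

\begin{definition}[Triple gadget]
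\label{def:triple}
Take a complete binary tree of height $H$, whose leaves we call \emph{slots}, and give every slot three holes $a,b,c$ as children.
At the root there are edges $\vin\to\seek$ and $\done\to\vout$.
A node $z$ above the slots, with children $z_0,z_1$, has the following edges, for $i=0,1$:
\begin{gather*}
\seek(z)\to\seek(z_i),\qquad \climb(z_i)\to\climb(z),\qquad \done(z_i)\to\done(z),\\
\climb(z_0)\to\first(z_1),\qquad \first(z)\to\first(z_0),\\
\nxt(z_0)\to\first(z_1),\qquad \nxt(z_1)\to\nxt(z).
\end{gather*}
A slot $y$ has the following edges:
\[
\begin{array}{lll}
\seek(y)\to\vin(a), & \first(y)\to\vin(b), & \first(y)\to\vin(c),\\
\vout(a)\to\climb(y), & \vout(b)\to\nxt(y), & \vout(c)\to\done(y).
\end{array}
\]
We say that a slot is in \emph{state} $0$, $1$, $2$ or $3$ if $(a,b,c)$ has values $(0,1,0)$, $(1,1,0)$, $(0,0,0)$ or $(0,1,1)$, respectively.
A \emph{triple} of slots $u<v<w$, in left-to-right order, determines the assignment that puts $u,v,w$ in states $1,2,3$ and all other slots in state $0$.
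The triple \emph{leans left} if some subtree contains $u$ and $v$ but not $w$, and \emph{leans right} otherwise.
\end{definition}

\begin{lemma}
\label{lem:lean}
The assignment of a triple has value $1$ just if the triple leans left.
\end{lemma}
\begin{proof}
A conducting path must pass through the $a$-hole of $u$ and climb to the left child of some node $z$.
It then goes to the leftmost slot $y$ of the right subtree of $z$, and through the $b$-holes of consecutive slots until it leaves by the $c$-hole of $w$.
This is possible just if $v<y\leq w$, i.e.\ just if the left subtree of $z$ contains $v$ but not $w$.
For a left-leaning triple, the lowest common ancestor of $u$ and $w$ is such a $z$.
\end{proof}

\begin{definition}[Hub]
\label{def:hub}
The \emph{hub} of length $N$ consists of a root with holes $c_1,\dots,c_9,d_1,\dots,d_9$, followed by a descending chain of $N$ nodes called \emph{legs}, each with holes $a_1,\dots,a_9,b_1,\dots,b_9$.
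Nine tracks run down the chain and nine run up.
For all $i,j\leq 9$ and every leg, the edges lead:
\begin{itemize}
\item from $\vin$ of the root to $\vin(c_i)$, and from $\vout(c_i)$ along the $i$th downward track to $\vin(a_i)$;
\item from $\vout(a_i)$ to $\vin(b_j)$ in the same leg;
\item from $\vout(b_j)$ along the $j$th upward track to $\vin(d_j)$, and from $\vout(d_j)$ to $\vout$ of the root.
\end{itemize}
\end{definition}

Thus the hub has value $1$ just if $c_i=a_i=b_j=d_j=1$ for some $i,j$ and some leg.

\subsection{Relation to \cite{BC06,BSSS06,MO25}}

The branching order of three leaves, and the climb-and-scan method of detecting it, are due to Boja\'nczyk and Colcombet \cite{BC06}.
Nesting a hard example once for each level of a formula is the strategy of \cite{BSSS06,tCS10}.
We present the example as a network with one entrance and one exit, so that the same program evaluates it at every depth of nesting.
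We also replace the analysis of deterministic runs in \cite{BC06} by a Ramsey argument, which applies to undirected graphs.

Martynova and Okhotin \cite{MO25} proved that tree-walking automata are not closed under complement.
We need a version of this fact for automata whose transitions vary from node to node (Lem.~\ref{lem:hub}).
The hub is designed to give a direct proof of that version by counting.
The subsequent elimination of subformulas, one at a time, is in the spirit of the restriction method for circuits \cite{FSS84}.

\section{Inexpressibility by deterministic and symmetric closure}
\label{sec:stc}

In this section we prove our first main result.

\begin{theorem}[Nondeterminism is necessary]
\label{thm:stc}
No $\STCL$ sentence is equivalent to $\Cond$ over finite binary trees.
Hence $\DTCL$ and $\STCL$ are strictly less expressive than $\TCL$ over these trees.
\end{theorem}

\subsection{Types and composition}

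A \emph{valuation} maps finitely many variables to nodes.

\begin{definition}[Types]
The type $\tp_0(t,\rho)$ records the domain of $\rho$, the atomic formulas true under $\rho$, and which variables denote the root.

Suppose $\tp_n$ is defined, and take fresh variables $x,y$.
The \emph{$n$-type of a node} $u$ is $\tp_n(t,\rho[x\mapsto u])$, and that of a pair $(u,v)$ is $\tp_n(t,\rho[x\mapsto u,y\mapsto v])$.
A set $E$ of $n$-types of pairs defines an undirected graph on $t$, joining $u$ and $v$ if $(u,v)$ or $(v,u)$ has type in $E$.
Let $\Conn_E$ be the set of all $(\theta,\theta')$ such that some node of $n$-type $\theta$ is connected in this graph to some node of $n$-type $\theta'$.
Then $\tp_{n+1}(t,\rho)$ consists of $\tp_n(t,\rho)$ and the map $E\mapsto\Conn_E$.
\end{definition}

The names of variables are immaterial, and there are finitely many $n$-types for each domain.
By induction, $\tp_n$ determines the truth of every $\STCL$ formula in which quantifiers and closures are nested at most $n$ deep.
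For quantifiers, note that $\Conn_\varnothing$ lists the types of nodes.
For closures, note that a node named by $\rho$ is the only node of its type.

The next lemma is a composition property of a familiar kind; see \cite{GtC12} for the case of $\TCL$.

\begin{lemma}[Composition]
\label{lem:comp}
Suppose $\tp_n(t,\rho)=\tp_n(t',\rho')$, and let $\sigma$ map further variables to nodes of $C$ other than its hole.
Then $\tp_n(C[t],\rho\cup\sigma)=\tp_n(C[t'],\rho'\cup\sigma)$.
\end{lemma}
\begin{proof}
We proceed by induction on $n$, the case $n=0$ being clear.
Suppose the $(n+1)$-types agree.
Call $n$-types \emph{local} if computed in $t$ or $t'$, and \emph{global} if computed in $C[t]$ or $C[t']$.
By the inductive hypothesis, in both trees alike:
\begin{itemize}
\item the global type of a node or pair inside the subtree is a function of its local type;
\item the global type of a pair with one node inside and one outside is a function of the outside node and the local type of the inside one;
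\item the global type of a node or pair outside does not depend on the subtree.
\end{itemize}
So, given a set $E$ of global types, the edges inside $t$ and inside $t'$ are defined by one set $E'$ of local types.
Take an $E$-path in $C[t]$.
Since $t$ and $t'$ agree on $\Conn_{E'}$, each maximal part of it inside $t$ can be replaced by a path inside $t'$ whose ends have the same local types.
This gives an $E$-path in $C[t']$ whose ends have the same global types as before.
The converse is symmetric.
\end{proof}

\subsection{Three slots in an undirected graph}

We use the following case of the Ramsey theorem for trees \cite{Deu75,BP10}.
Here a set of leaves \emph{spans} the tree formed by those leaves and their lowest common ancestors.

\begin{theorem}[Ramsey for pairs of leaves]
\label{thm:ramsey}
For all $c,h$ there is $H$ as follows.
For every $c$-colouring of the pairs of leaves of the complete binary tree of height $H$, some set of leaves spanning a complete binary tree of height $h$ has all its pairs of the same colour.
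\end{theorem}

\begin{definition}[Switched graphs]
A \emph{$k$-switched graph} over the slots of a triple gadget consists of:
\begin{itemize}
\item a finite undirected graph of \emph{fixed} edges, with two \emph{terminal} vertices;
\item for each slot $y$, a list of $k$ vertices called its \emph{ports}, with different slots having disjoint lists;
\item for each slot $y$ and state $s$, a set $F_y^s$ of additional edges between ports of $y$.
\end{itemize}
It \emph{accepts} a triple if the terminals are connected once we add $F_y^s$ for every slot $y$, where $s$ is the state that the triple gives to $y$.
\end{definition}

\begin{lemma}[Three slots]
\label{lem:three}
For all $k,m\geq1$ there is $H$ as follows.
Given $m$ many $k$-switched graphs over the triple gadget of height $H$, there are a left-leaning and a right-leaning triple that are accepted by exactly the same ones.
\end{lemma}
\begin{proof}
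We first consider one switched graph.
Let $G$ be the multigraph obtained by putting all slots in state $0$.
Choose a rooted spanning tree in each component of $G$, and let $\pi(p)$ be the set of edges on the path from a vertex $p$ to its root.
A \emph{cut} is the set of all edges leaving some set of vertices.
Cuts form a subspace of the $\mathbb F_2$-vector space of edge sets.\footnote{Testing connectivity after edge deletions through this subspace is a known algorithmic technique; see \cite{PT11}.}

For a triple $(u,v,w)$ put $F=F_u^0\cup F_v^0\cup F_w^0$.
Acceptance is determined by $F_u^1,F_v^2,F_w^3$ together with connectivity in $G-F$ among the terminals and the ports of $u,v,w$.
Moreover, vertices $p,q$ in the same component of $G$ are disconnected in $G-F$ just if:
\begin{equation}
\label{eq:cut}
\text{for some cut } K\subseteq F,\quad |K\cap\pi(p)|+|K\cap\pi(q)| \text{ is odd.}
\end{equation}
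Indeed, the sum is odd just if $p$ and $q$ are on opposite sides of $K$.
If they are disconnected, we may take for $K$ the edges leaving the component of $p$ in $G-F$.

Identify an edge between ports of a slot with the pair of their indices.
For a set $J$ of such pairs, let $[J]_y$ be the class of $J\cap F_y^0$ modulo cuts.
Colour a pair of slots $y<y'$ by the following data, for each of the $m$ graphs:
\begin{enumerate}[(i)]
\item the sets $F_y^s$ and $F_{y'}^s$, for all $s$;
\item which of the terminals and the ports of $y,y'$ share a component of $G$;
\item for each of these vertices $p$, which edges of $F_y^0$ and $F_{y'}^0$ lie in $\pi(p)$;
\item for which $J$ we have $[J]_y=[J]_{y'}$.
\end{enumerate}
The number of colours is bounded in terms of $k,m$.
By Thm.~\ref{thm:ramsey}, for large $H$ there is a monochromatic set $Y$ spanning a complete binary tree whose four quarters $Y_1<Y_2<Y_3<Y_4$ each have more than $m2^{3k^2}$ slots.

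By (i)--(iii) and \eqref{eq:cut}, acceptance of a triple from $Y$ depends only on which subsets of $F$ are cuts.
That is, it depends only on which equations of the following form hold:
\begin{equation}
\label{eq:dep}
[J_1]_u+[J_2]_v+[J_3]_w=0.
\end{equation}
By (iv), each map $y\mapsto[J]_y$ is either constant or injective on $Y$.
If all three maps in \eqref{eq:dep} are constant, the equation holds for all triples from $Y$ or for none.
Otherwise one of $u,v,w$ is determined by the other two, so the equation holds for at most a fraction $1/|Y_1|$ of the triples in $Y_1\times Y_2\times Y_3$.
There are at most $m2^{3k^2}$ equations altogether, so some triple in this product satisfies no equation of the second kind.
The same is true of $Y_2\times Y_3\times Y_4$.
The first triple leans left, the second leans right, and they satisfy the same equations.
\end{proof}

\subsection{Putting it all together}

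Call $(t^0,t^1)$ an \emph{$n$-pair} if $t^1$ conducts, $t^0$ does not, and they have the same $n$-type under the empty valuation.
Call it \emph{strong} if, in addition, the same $n$-types of nodes occur in both.

\begin{lemma}
\label{lem:step}
If there is an $n$-pair then there is a strong $n$-pair.
If there is a strong $n$-pair then there is an $(n+1)$-pair.
\end{lemma}
\begin{proof}
Let $(t^0,t^1)$ be an $n$-pair.
Fill each hole of a triple gadget by $t^0$ or $t^1$ according to its value.
The subtree at a slot is then one of four trees, according to the state of the slot.
These have the same $n$-type, by Lem.~\ref{lem:comp}.
So, by Lems.~\ref{lem:lean} and~\ref{lem:comp}, any right-leaning and any left-leaning triple yield an $n$-pair.

Call the $n$-type of a node in the subtree at a slot its \emph{local} type, and its $n$-type in the whole tree its \emph{global} type.
Applying Lem.~\ref{lem:comp} to one slot at a time, we obtain:
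\begin{itemize}
\item[$(*)$] The global type of a node or pair is independent of the states of the slots that it does not meet.
If it meets slot $y$ in a single node, then it depends on that node and on the state of $y$ only through the local type of the node.
\end{itemize}

For the first claim, associate to each slot the map from local to global types given by $(*)$.
The number of possible maps is independent of $H$.
Colour pairs of slots by their maps and apply Thm.~\ref{thm:ramsey}.
For large $H$ we obtain slots $y_1<y_2<y_3<y_4$ that span a complete tree of height $2$ and have the same map.
The triples $(y_1,y_2,y_3)$ and $(y_2,y_3,y_4)$ lean in opposite directions.
Each puts all four states on these four slots, and state $0$ elsewhere.
So the same global types of nodes occur in the two trees.

For the second claim, suppose $(t^0,t^1)$ is strong.
By Lem.~\ref{lem:comp}, the same local types $\theta_1,\dots,\theta_k$ occur in a slot in each of its four states.
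Fix a set $E$ of global types of pairs, and global types $\Theta,\Theta'$ of nodes.
Extend the graph defined by $E$ with two terminals, adjacent to all nodes of type $\Theta$ and $\Theta'$ respectively.
Then $(\Theta,\Theta')\in\Conn_E$ just if the terminals are connected.

We turn this into a $k$-switched graph.
Its vertices are the terminals, the nodes above the slots, and ports $(y,\theta_i)$, standing for the nodes of local type $\theta_i$ in slot $y$.
By $(*)$, the edges that do not lie within a single slot induce well-defined fixed edges, independent of all states.
Call a port \emph{active} if it meets a fixed edge.
Let $F_y^s$ join two active ports of $y$ if, in state $s$, a node of the one is connected to a node of the other within the slot.
By $(*)$, this does not depend on the other slots.

A path between the terminals in the original graph enters and leaves slots at active ports, so it induces a path in the switched graph.
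Conversely, all nodes of an active port have a common neighbour outside their slot, because no port is empty.
They are therefore connected to each other, and paths of the switched graph lift to the original one.
So the switched graph accepts a triple just if $(\Theta,\Theta')\in\Conn_E$ in the tree of that triple.

Neither $k$ nor the number $m$ of choices of $(E,\Theta,\Theta')$ depends on $H$.
Hence Lem.~\ref{lem:three} gives two triples, leaning in opposite directions, whose trees agree on every $\Conn_E$.
These trees form an $(n+1)$-pair.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{thm:stc}]
The two constants form a $0$-pair, so by Lem.~\ref{lem:step} there is an $n$-pair for every $n$.
An $\STCL$ sentence of nesting depth $n$ has the same truth value on both members of an $n$-pair, whereas $\Cond$ does not.
The last assertion follows by Rem.~\ref{rem:dtc} and the standard translation.
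\end{proof}

Deterministic tree-walking automata with any fixed finite number of nested pebbles recognise only $\DTCL$-definable languages \cite{EH07}.
Since $\Cond$ tests only letters and being the root, we conclude:

\begin{corollary}[No determinisation]
Some nondeterministic tree-walking automaton without pebbles is not equivalent to any deterministic tree-walking automaton with nested pebbles.
\end{corollary}

\section{Inexpressibility in PDL with converse}
\label{sec:cpdl}

We turn to our second main result.

\begin{theorem}[Loops are necessary]
\label{thm:cpdl}
No $\CPDL$ formula is equivalent to $\Even$ over finite binary trees.
Hence $\CPDL$ is strictly less expressive than $\CPDL+\lp$, and than parameter-free $\TCL$, over these trees.
\end{theorem}

Throughout this section we fix a $\CPDL$ formula $A$.
We list its subformulas of the form $\langle\alpha\rangle B$, including those inside tests, as $D_1,\dots,D_d$, each after its own subformulas.
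We treat them in turn.
For each one, we first make its automaton depend monotonically on the values of certain subtrees, and then remove the dependence of its truth value on them altogether.

\subsection{Some conventions on automata and families}

For $D_j=\langle\alpha\rangle B$, take an automaton for $\alpha$ with initial state $q_0$.
Add a state $\star$, entered from the final states by the test $B?$, with self-loops labelled $l^-$ and $r^-$.
We may assume that all these automata have the same set $Q$ of states, and we put $k=|Q|$.
On a tree, the automaton induces a directed graph of \emph{configurations} $(x,q)$.
A configuration is \emph{accepting} if it reaches the state $\star$ at the root.
Thus $D_j$ holds at $x$ just if $(x,q_0)$ is accepting.

All hubs below have the same length $N$, which depends only on $k$ and is chosen in Lem.~\ref{lem:hub}.
Let $\Gamma_1$ be the hub, and let $\Gamma_{h+1}$ be the hub with a copy of $\Gamma_h$ in every hole.

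\begin{definition}[Families]
A \emph{family of height $h$} consists of a tree $C$ with one hole (possibly just the hole) and, for each hole $i$ of $\Gamma_h$, trees $t_i^0$ and $t_i^1$.
All these trees are built from hubs and constants, and $t_i^1$ conducts while $t_i^0$ does not.
For an assignment $\bx$ to $\Gamma_h$, the tree $T(\bx)$ is obtained from $C[\Gamma_h]$ by putting $t_i^{x_i}$ in hole $i$.
We call this subtree \emph{module} $i$, and the nodes outside the modules the \emph{frame}.

A formula is \emph{settled} if its truth value at each node of the frame is independent of $\bx$, and its truth values in module $i$ depend only on $x_i$.
\end{definition}

We refine a family of height $h$ in two ways.
\begin{itemize}
\item \emph{Zooming.} Choose a bottom copy of $\Gamma_{h'}$, with $h'\leq h$, and give value $0$ to all holes outside it. The result has height $h'$.
\item \emph{Merging.} In every bottom copy of $\Gamma_{h'}$, with $h'<h$, choose an assignment of value $0$ and one of value $1$. Use the resulting trees as the two versions of a new module. The result has height $h-h'$.
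\end{itemize}
Settled formulas stay settled under both operations.
Letters are always settled, and so are Boolean combinations of settled formulas.

Until Sec.~\ref{ssec:together}, we consider families in which $D_1,\dots,D_{j-1}$ are settled, and we work with the automaton for $D_j$.
All its tests are then settled.
So the edges between configurations in module $i$ depend only on $x_i$, and all other edges are independent of $\bx$.

\begin{definition}[Returns and rectangles]
A \emph{return} of a subtree with root $x$ is a pair $(p,q)$ such that $(x,p)$ reaches $(x,q)$ within the subtree.
We write $Z_i$ and $O_i$ for the sets of returns of module $i$ when $x_i=0$ and $x_i=1$, respectively.
A \emph{rectangle} is a set $P\times P'$ with $P,P'\subseteq Q$.
\end{definition}

\subsection{Wires}

We need some facts about paths through a long chain of legs.
A \emph{behaviour} is a reflexive and transitive relation on two disjoint copies of $Q$, its \emph{top} and \emph{bottom} boundaries.
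The \emph{chain} $s_1|\cdots|s_n$ is the graph obtained by identifying the bottom of each behaviour with the top of the next.
The \emph{product} $s_1\cdots s_n$ is its reachability relation on the two outer boundaries.
Behaviours form a finite semigroup.
Replacing consecutive factors of a chain by others with the same product does not affect reachability among the remaining boundaries; we use this fact freely.

A \emph{crossing} of $s$ is a pair $(p,q)$ such that $p$ at the top reaches $q$ at the bottom.
Everything in this subsection has a mirror image for upward crossings.

\begin{definition}[Wires]
Let $g$ be an idempotent behaviour.
We write $p\to_g q$ if, in $g|g|g$, state $p$ on the first inner boundary reaches $q$ on the second.
This relation is transitive, as can be seen in $g|g|g|g$.
A \emph{$g$-wire} is a state $r$ with $r\to_g r$.
A \emph{$g$-class} is an equivalence class of $g$-wires under mutual $\to_g$.
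A state $r$ \emph{passes $s$ over $g$} if, in $g|s|g$, it reaches itself from the first inner boundary to the second.
\end{definition}

\begin{lemma}[Wires]
\label{lem:wires}
Let $f,g$ be idempotent behaviours with $gf=fg=f$.
Say that a $g$-class $X$ \emph{carries} $(p,q)$ if, for every $r\in X$, there is a path in $g|g$ from $p$ at the top to $q$ at the bottom via $r$ on the middle boundary.
\begin{enumerate}[(a)]
\item Every crossing of $g$ is carried by some $g$-class. The crossings carried by one class form a rectangle.
\item If a member of $X$ passes $f$ over $g$, then every crossing carried by $X$ is a crossing of $f$.
\item A $g$-class that meets an $f$-class is contained in it.
\item Every $f$-class contains a $g$-class. If it contains only one, then the members of that $g$-class pass $f$ over $g$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Realise the crossing in a chain of $k+2$ copies of $g$.
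Among the first visits to the $k+1$ inner boundaries, two have the same state $r$, which is therefore a $g$-wire.
If $r'$ is in its class then $r\to_g r'\to_g r$, so the path can be diverted through $r'$.
The second assertion holds since the conditions on $p$ and on $q$ are independent.

(b) Let $r$ be that member, and consider $g|f|g$, whose product is $f$.
Since $f=gf$, the top state $p$ reaches $r$ on the first inner boundary.
From there we reach $r$ on the second.
Since $f=fg$, we then reach $q$ at the bottom.

(c) Suppose $p\to_g q\to_f r$.
In $f|g|g|g|f|f$, state $p$ on the second inner boundary reaches $q$ on the third, which reaches $r$ on the fifth.
So $p\to_f r$.
Symmetrically, $p\to_f q\to_g r$ implies $p\to_f r$.
The claim follows from these two implications.

(d) Let $r$ belong to the $f$-class, and consider the chain
\[
f\,|\,f\,|\,\underbrace{g\,|\,g\,|\,f\,|\,g\,|\,g}\,|\,f\,|\,f.
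\]
There is a path from $r$ on the first inner boundary to $r$ on the last.
Some part of it crosses the bracketed stretch without leaving it.
That part begins with a crossing of the upper $g|g$ and ends with a crossing of the lower $g|g$.
By (a), we may divert these through $g$-wires $r_1$ and $r_2$ on their middle boundaries.
Then $r\to_f r_i\to_f r$, so by (c) the $f$-class contains the $g$-classes of $r_1$ and $r_2$.
If it contains only one $g$-class, we may take $r_1=r_2$ to be any member of it.
The path between them stays in $g|gfg|g$, so this member passes $f$ over $g$.
\end{proof}

\subsection{Making returns monotone}

The next lemma rests on a simple count: a leg has only $18$ holes, but the hub can ask $81$ different questions about it.

\begin{lemma}[Hub]
\label{lem:hub}
There is $N$, depending only on $k$, such that the following holds for every bottom hub of a family and every $\delta\geq1$.
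Suppose that, for each module $i$ of this hub, $Z_i\setminus O_i$ is covered by at most $\delta$ rectangles contained in $Z_i$.
Then the hub has assignments of values $0$ and $1$, with sets of returns $Z$ and $O$ respectively, such that $Z\setminus O$ is covered by at most $\delta-1$ rectangles contained in $Z$.
\end{lemma}
\begin{proof}
Enumerate the pairs in $\{1,\dots,9\}^2$ by $n=1,\dots,81$.
If $(u,v)$ is the $n$th pair, let $\lambda_n$ be the assignment to a leg in which only $a_u$ and $b_v$ have value $1$.
Let $\kappa_n$ be the assignment to the holes of the root in which only $c_u$ and $d_v$ have value $1$.
Let $\lambda_0$ be the zero assignment to a leg.
If the root has $\kappa_n$ and the legs have assignments among $\lambda_0,\dots,\lambda_{81}$, then the hub has value $1$ just if $\lambda_n$ occurs.

\smallskip\noindent\emph{Homogeneous blocks.}
For legs $y<y'$, consider the segment from $y$ down to just before $y'$.
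It has a behaviour, whose boundaries are the configurations at $y$ and at $y'$.
Colour $(y,y')$ by the $82$ behaviours obtained by assigning one of $\lambda_0,\dots,\lambda_{81}$ to $y$ and $\lambda_0$ to the other legs of the segment.
By Ramsey's theorem, for any $M$ and large enough $N$, there are $M+1$ legs all of whose pairs have the same colour $(\beta_0,\dots,\beta_{81})$.
They delimit $M$ consecutive \emph{blocks}, and for $M\geq 2$ the behaviour $e:=\beta_0$ is idempotent.

Take an exponent $\nu\geq1$ such that the $\nu$th power of every behaviour is idempotent, and define:
\[
s_n:=e\beta_ne,\qquad e_0:=e,\qquad e_n:=(e_{n-1}\,s_n\,e_{n-1})^\nu.
\]
Each $e_n$ is idempotent, with $e_{n-1}e_n=e_ne_{n-1}=e_n$ and $ee_n=e_ne=e_n$.
It is the behaviour of a sequence of blocks using exactly $\lambda_0,\dots,\lambda_n$, whose length is bounded in terms of $k$.
Choose $M$ above these bounds; this determines $N$.
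Padding with $e$, we may realise each $e_n$ on all $M$ blocks.

\smallskip\noindent\emph{Counting classes.}
Fix one block, assigned $\lambda_0$, and insert its actual configuration graph for $\beta_0$ in $e|e|\beta_0|e|e$.
Every $e$-wire has a path in this graph from itself on the first inner boundary to itself on the last.
Call the wire \emph{safe} if some such path uses only returns from $Z_i\cap O_i$ at each of the $18$ modules $i$ of the first leg of the block.

A safe wire passes $e$ and every $s_n$ over $e$.
Among behaviours $s$ with $es=se=s$, those that a given wire passes over $e$ are closed under products.
So a safe wire passes every $e_n$ over $e$.
It follows that it is an $e_n$-wire, and that it passes $e_n$ over $e_{n-1}$.

Call a class \emph{unsafe} if it contains no safe wire, and let $m_n$ be the number of unsafe $e_n$-classes.
For each unsafe $e$-class, choose a member and a path as above.
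This path uses a return from one of the at most $18\delta$ given rectangles at the first leg.
If the paths for $r$ and $r'$ use the same rectangle, we can switch from either to the other there.
Then $r\to_e r'\to_e r$, so the two classes coincide.
Hence $m_0\leq18\delta$.

Call an $e_{n-1}$-class \emph{blocked at $n$} if none of its members passes $e_n$ over $e_{n-1}$.
Such a class is unsafe.
By Lem.~\ref{lem:wires}(c,d), the unsafe $e_n$-classes contain $z_1,\dots,z_{m_n}\geq1$ many $e_{n-1}$-classes respectively, all of them unsafe.
Let $z$ be the number of remaining unsafe $e_{n-1}$-classes, so that $m_{n-1}-m_n=z+\sum_i(z_i-1)$.
By Lem.~\ref{lem:wires}(d), the number of classes blocked at $n$ is at most
\[
z+\sum_{z_i\geq2}z_i\ \leq\ 2(m_{n-1}-m_n).
\]
Summing over $n$ gives at most $36\delta$.
The same bound holds for the upward direction.
Since $72\delta<81\delta$, there is some $n$ at which fewer than $\delta$ classes are blocked, counting both directions.

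\smallskip\noindent\emph{The two assignments.}
For this $n$, assign $\kappa_n$ to the root and $\lambda_0$ to all legs outside the blocks.
On the blocks, realise $g:=e_{n-1}$ for the first assignment and $f:=e_n$ for the second.
Their values are $0$ and $1$.

A blocked class carries a rectangle $P\times P'$ of crossings of $g$.
Working in the hub under the first assignment, let $\hat P$ be the set of states at its root that reach $P$ on the entry boundary.
Let $\hat P'$ be the set of states at its root that are reachable from $P'$ on the exit boundary.
Then $\hat P\times\hat P'\subseteq Z$, and there are at most $\delta-1$ such rectangles.

Take a path for a return in $Z$ that lies in none of them.
It splits into parts outside the blocks, parts that enter and leave the blocks on the same side, and crossings of $g$.
Parts of the first kind exist under both assignments.
So do those of the second kind, since $f=gfg$.
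Each crossing is carried by a class that is not blocked, so it is a crossing of $f$ by Lem.~\ref{lem:wires}(a,b).
Hence the return lies in $O$.
\end{proof}

\begin{corollary}[Monotonicity]
\label{cor:mono}
A family of height $h+k$, with $h\geq1$, can be refined to one of height $h$ in which $Z_i\subseteq O_i$ for every module $i$.
\end{corollary}
\begin{proof}
Each $Z_i$ is the union of its $k$ rows, which are rectangles.
Merge all bottom hubs using Lem.~\ref{lem:hub}, $k$ times in succession.
\end{proof}

\subsection{Settling a diamond}

\begin{proposition}[Settling]
\label{prop:settle}
For every $h\geq1$ there is $h'$ as follows.
Every family of height $h'$ in which $D_1,\dots,D_{j-1}$ are settled can be refined to one of height $h$ in which $D_j$ is settled too.
\end{proposition}
\begin{proof}
Choose $c$ with $4^c>k^2$, and put $h'=k+k(c+h)+h$.
We first apply Cor.~\ref{cor:mono}, after which $Z_i\subseteq O_i$ for all $i$.
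Acceptance of a configuration at a frame node, or at the root of a module, is determined by the edges outside the modules and the returns of the modules.
It is therefore monotone in $\bx$.

Call $(p,q)\in O_i\setminus Z_i$ \emph{relevant} if state $p$ at the root of module $i$ is not accepting in $T(\zero)$.
We maintain $Z_i\subseteq O_i$, together with a cover of the relevant returns of each module by at most $\delta$ rectangles contained in $O_i$.
Initially $\delta=k$.
Call such a rectangle $P\times P'$ \emph{live} if some state in $P'$, at the root of its module, is accepting in $T(\zero)$.
We show that either we can finish, or we can decrease $\delta$ at a cost of $c+h$ in height.
This suffices, since Case~1 below applies when $\delta=0$.

\smallskip\noindent$\triangleright$ \textbf{Case 1.}
\emph{Some bottom copy of $\Gamma_h$ has no live rectangle.}

Zoom to this copy, which leaves $T(\zero)$ unchanged.
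Consider the configurations at frame nodes and module roots that are not accepting in $T(\zero)$.
This set is closed under edges outside the modules and under each $Z_i$.
As no rectangle is live, it is also closed under each $O_i$.
So its members are not accepting in any $T(\bx)$.
By monotonicity, acceptance at frame nodes and module roots is thus independent of $\bx$.
A configuration inside module $i$ is accepting just if it reaches, within the module, an accepting configuration at the root of the module.
This depends only on $x_i$, so $D_j$ is settled.

\smallskip\noindent$\triangleright$ \textbf{Case 2.}
\emph{Every bottom copy of $\Gamma_h$ has a module with a live rectangle.}

We shall merge each bottom copy $\Delta$ of $\Gamma_{c+h}$.
By fixing the other holes, a hub can be made to compute the value of any one of its holes, or the conjunction of four suitable ones.
So $\Delta$ has a set $I$ of $4^c$ modules, each with a chosen live rectangle $R_i$, and values for its other holes under which it computes $\bigwedge_{i\in I}x_i$.
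Let $\bx^+$ use these values, $1$ on $I$, and $0$ outside $\Delta$.
Let $\bx^i$ differ from $\bx^+$ only by $x_i=0$.
Write $O$ and $Z^i$ for the returns of $\Delta$ under $\bx^+$ and $\bx^i$, so that $Z^i\subseteq O$.
Let $U_i$ consist of those $(p,q)\in O\setminus Z^i$ for which $p$, at the root of $\Delta$, is not accepting in $T(\bx^i)$.

Each rectangle $P\times P'$ of module $i$ has a \emph{lift} $\hat P\times\hat P'\subseteq O$.
Here $\hat P$ consists of the states at the root of $\Delta$ that reach $P$ at the root of module $i$, and $\hat P'$ of those reachable from $P'$, within $\Delta$ under $\bx^+$.
We claim that, for some $i\in I$, the set $U_i$ is covered by the lifts of the rectangles of module $i$ other than $R_i$.

Suppose not, and choose an uncovered pair in each $U_i$.
Since $|I|>k^2$, the same pair $(p,q)$ is chosen for distinct $i,i'$.
Take a path witnessing $(p,q)\in O$, split into returns of modules and edges outside them.
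Since $(p,q)\notin Z^i$, it uses a return in $O_i\setminus Z_i$ at module $i$.
The part before the first such use exists in $T(\bx^i)$, where $p$ is not accepting.
So that return starts at a configuration that is not accepting in $T(\bx^i)$, nor therefore in $T(\zero)$.
Hence the return is relevant and, as $(p,q)$ is uncovered, it must lie in $R_i$.
The same holds for $i'$.

Say the first use at $i$ precedes that at $i'$.
Then the path up to the first use at $i$ exists in $T(\bx^{i'})$.
In that tree module $i$ has value $1$, so we may continue to any second coordinate of $R_i$.
One of these is accepting in $T(\zero)$, hence in $T(\bx^{i'})$.
Thus $p$ is accepting in $T(\bx^{i'})$, contradicting $(p,q)\in U_{i'}$.
This proves the claim.

Now merge every such $\Delta$, using $\bx^i$ and $\bx^+$ for an $i$ given by the claim.
The new tree $T(\zero)$ is an old tree $T(\bx)$ with $\bx\geq\bx^i$.
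So the relevant returns of the new module lie in $U_i$, and are covered by at most $\delta-1$ rectangles contained in $O$.
\end{proof}

\subsection{Putting it all together}
\label{ssec:together}

\begin{proof}[Proof of Thm.~\ref{thm:cpdl}]
Start from a family of sufficient height whose modules are the constants, and apply Prop.~\ref{prop:settle} for $j=1,\dots,d$.
We obtain a family of height $2$ in which $A$ is settled.
The root belongs to the frame, so $A$ has the same truth value on every $T(\bx)$.
We show that $\Even$ does not.

Choose one bottom hub.
Set $c_1=d_1=1$ there, set $a_1=\xi$ and $b_1=\eta$ in its first leg, and give value $0$ to all other holes of the family.
The formula $\lp(\alpha_0)$ holds exactly at those roots of hubs and constants whose subtrees conduct.
The chosen hub has value $\xi\eta$.
All other hubs of $\Gamma_2$ have value $0$, since at most one of their holes has value $1$.
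In particular, the values of the hubs outside $\Gamma_2$ and its modules do not vary.
So the number of nodes satisfying $\lp(\alpha_0)$ has the form
\[
n_0+n_1(\xi)+n_2(\eta)+\xi\eta,
\]
where $n_1$ and $n_2$ count the nodes in the two varying modules.
The sum of this expression over the four choices of $(\xi,\eta)$ is odd.
Hence its parity is not constant, and $A$ is not equivalent to $\Even$.
\end{proof}

On binary trees, the child and sibling axes of XPath and their converses are $\CPDL$ programs, and the four moves of $\CPDL$ are Regular XPath expressions.
Thus we have:

\begin{corollary}
Regular XPath is strictly less expressive than its extensions by loops \cite{tC06} and by relativisation to subtrees \cite{tCS10}, even for properties of the root.
\end{corollary}

\section{Conclusions}
\label{sec:conclusions}

We showed that, over finite ordered binary trees, $\TCL$ is strictly stronger than its deterministic and symmetric fragments (Thm.~\ref{thm:stc}), and than $\PDL$ with converse (Thm.~\ref{thm:cpdl}).
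Both separations are witnessed within $\CPDL+\lp$.
For proof theory, this means that a completeness theorem over the standard translation, such as that of \cite{DG22}, leaves some $\TCL$ properties of finite trees untouched, even if it is extended to converse programs.

Two neighbouring questions are not answered by our arguments.
The first is whether positive $\TCL$ is closed under negation on finite trees.
Lem.~\ref{lem:hub} goes in this direction, but it needs tests that are settled, and a positive test that is confined to a subtree can evaluate that subtree.
The second is whether parameters can be eliminated, i.e.\ whether $\CPDL+\lp$ already exhausts $\TCL$ on these trees.

\end{document}
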